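\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\renewcommand{\P}{\mathbb P}
\newcommand{\ddc}{dd^c}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\rmax}{\widetilde{\max}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Excess intersections and the number of periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

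\begin{abstract}
Let $f$ be a holomorphic self-map of a compact K\"ahler manifold with one dynamical degree $\lambda$ larger than all the others, and let $\lambda_*$ be the next largest. We prove that $f$ has $\lambda^n+O(e^{\epsilon n}(\lambda\lambda_*)^{n/2})$ isolated periodic points of period $n$, and that they equidistribute with the same error. The exponent is optimal. We also obtain the asymptotic $\lambda^n+o(\lambda^n)$ for every algebraically stable surface map with small topological degree. This answers a question of Dinh--Nguy\^en--Truong in the two situations where Vu obtained the asymptotic after adding exotic periodic points.
\end{abstract}

\maketitle

\noindent{\bf Classification AMS 2020}: 32H50, 32U40, 37F80, 37P30.

\tableofcontents

\section{Introduction}

The Lefschetz formula counts the periodic points of a holomorphic map when the graphs of its iterates meet the diagonal properly. In general they do not, and an unknown part of the Lefschetz number is carried by components of positive dimension. Our first aim is to bound this part for holomorphic maps. Our second aim is to show that it is negligible for large classes of meromorphic maps.

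Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k$ and $f$ a dominant meromorphic self-map of $X$. Put $\omega_j:=(f^j)^*\omega$. The dynamical degrees and the algebraic entropy of $f$ are
$$d_q:=\lim_{n\to\infty}\Big(\int_X\omega_n^q\wedge\omega^{k-q}\Big)^{1/n},\qquad h_a(f):=\max_{0\le q\le k}\log d_q .$$
The sequence $(d_q)$ is log-concave. We say that $f$ has a \emph{dominant degree} if there is $p$ with $d_p>d_q$ for all $q\ne p$. We then write
$$\lambda:=d_p,\qquad \lambda_*:=\max_{q\neq p}d_q .$$

Let $\Gamma_n$ be the graph of $f^n$ and $\Delta$ the diagonal of $X^2$. Denote by $\Per_n$ the set of isolated points of $\Gamma_n\cap\Delta$, by $\nu_x$ their multiplicities, and by $P_n$ the sum of these multiplicities. Dinh--Nguy\^en--Truong \cite{DNT17} proved that $P_n\le e^{nh_a(f)+o(n)}$ and asked when $P_n=\lambda^n+o(\lambda^n)$. Vu \cite[Th.~1.1]{Vu} obtained this asymptotic for a larger number $\tilde P_n$, which also counts certain non-isolated points, called \emph{exotic} (see Section \ref{s:graph}). His theorem covers two situations:

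$(a)$ $f$ is holomorphic and has a \emph{simple action on cohomology}. This means that $f$ has a dominant degree, that $\lambda$ is a simple eigenvalue of $f^*$ on $H^{p,p}(X)$, and that the other eigenvalues have smaller modulus.

$(b)$ $X$ is a surface, $f$ is algebraically stable and $d_2<d_1$.

Here is our first main result.

\begin{theorem}\label{t:holo}
Let $f$ be a surjective holomorphic self-map of $X$ with a dominant degree. Then $f$ has a simple action on cohomology, and for every $\epsilon>0$ we have
\begin{equation}\label{e:count}
P_n=\lambda^n+O\big(e^{\epsilon n}(\lambda\lambda_*)^{n/2}\big),\qquad \tilde P_n-P_n=O\big(e^{\epsilon n}(\lambda\lambda_*)^{n/2}\big).
\end{equation}
Moreover, there is an invariant probability measure $\mu$ such that
\begin{equation}\label{e:equi}
\Big|\sum_{x\in\Per_n}\nu_x\phi(x)-\lambda^n\int\phi\,d\mu\Big|\le C_\epsilon e^{\epsilon n}(\lambda\lambda_*)^{n/2}\|\phi\|_{\mathcal C^2}
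\end{equation}
for every $\phi\in\mathcal C^2(X)$. When $X=\P^k$, one can replace $(\lambda\lambda_*)^{n/2}$ by $\lambda_*^n$.
\end{theorem}

Both exponents are optimal, see Remark \ref{r:sharp}. For an endomorphism of $\P^k$ of algebraic degree $\delta\ge2$, the speed of equidistribution is thus $e^{\epsilon n}\delta^{-n}$.

Our second main result concerns meromorphic maps. Let $P_n^\circ\le P_n$ count, with multiplicity, the points of $\Per_n$ whose orbit avoids the indeterminacy set $I(f)$. The case $p=k$ is settled in \cite{DNT15}.

\begin{theorem}\label{t:mero}
Let $X$ be a projective manifold or a compact K\"ahler surface. Let $f$ be a dominant meromorphic self-map of $X$ with a dominant degree $\lambda=d_p$, $p<k$.

$(i)$ We have $\limsup\lambda^{-n}P_n^\circ\ge1$. In particular, $\limsup\frac1n\log P_n=h_a(f)$.

$(ii)$ In situation $(b)$, we have $P_n=\lambda^n+o(\lambda^n)$ and $\tilde P_n-P_n=o(\lambda^n)$.

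$(iii)$ If $X=\P^k$ and $(f^n)^*=(f^*)^n$ on $H^{p,p}(X)$ for all $n$, then $P_n^\circ=\lambda^n+o(\lambda^n)$.
\end{theorem}

No energy condition is assumed. Call an invariant probability measure \emph{adapted} if it integrates the logarithm of the distance to the union of $I(f)$ and the critical set. We deduce Theorem \ref{t:mero} from a criterion of Luo--Zhou \cite{LZb} and from Theorem \ref{t:mme} below, which produces an adapted measure of entropy $\log\lambda$ for a Galois conjugate of $f$. For maps defined over a number field no conjugation is needed. This gives for them the measure of maximal entropy whose existence is part of Guedj's conjecture \cite{Gue}.

The closest earlier results are the following.

$\bullet$ Luo--Zhou \cite{LZa} proved the asymptotic and the equidistribution, without a rate, for automorphisms in situation $(a)$. Their criterion \cite{LZb} applies once the sharp upper bound and an adapted measure of maximal entropy are known. The upper bound in $(a)$ and $(b)$ is due to \cite{DNV,DNT17}.

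$\bullet$ De Th\'elin--Dinh--Kaufmann obtained an exponential rate, with a non-optimal exponent, for endomorphisms of $\P^k$ \cite{TDK1}, and an exponential rate for H\'enon maps \cite{TDK2}. See also \cite{Oku} for dimension one.

$\bullet$ Situation $(b)$ was known under energy and integrability conditions by Diller--Dujardin--Guedj \cite{DDG}. Li \cite{Li} proved the asymptotic for all birational maps of projective surfaces with $d_1>1$.

$\bullet$ The simplicity of $d_1$ is due to Truong \cite{Tru}. Hu \cite{Hu} found the threshold $\sqrt{d_{p-1}d_{p+1}}$ of our Theorem \ref{t:gap} in the growth of the degree sequence.

The proof of Theorem \ref{t:holo} studies the set where $f^n$ is exponentially close to the identity. This set is almost invariant. Hence, if one of its components is large at some time, it can be shifted so as to be large at time $n/2$, where cohomology leaves little room. In Theorem \ref{t:mero}, the idea of using heights comes from Jonsson--Reschke \cite{JR} (see also \cite{GV}), and that of choosing a good complex embedding by means of Moriwaki heights comes from Li \cite{Li}.

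We do not obtain an error term for meromorphic maps. Nor do we prove the upper bound $P_n^\circ\le\lambda^n+o(\lambda^n)$ for all rational maps with a dominant degree. By Section \ref{s:per}, that bound is all that is now missing for their exact asymptotic.

Section \ref{s:coh} deals with cohomology and Section \ref{s:balls} with dynamical balls. In Section \ref{s:graph} we intersect $\Gamma_n$ with $\Delta$, and in Section \ref{s:height} we estimate heights of orbits. The main theorems are proved in Section \ref{s:per}.

\section{Action on the cohomology groups}\label{s:coh}

In this section $f$ is holomorphic and has a dominant degree. Recall that $d_q$ is the spectral radius of $f^*$ on $H^{q,q}(X)$, and that $f_*f^*=f^*f_*=d_k\,\id$ on cohomology. Put
$$(j_n,\kappa):=\big(\lfloor n/2\rfloor,\sqrt{\lambda\lambda_*}\big)\ \text{ if }p<k,\qquad (j_n,\kappa):=(0,\lambda_*)\ \text{ if }p=k.$$

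\begin{lemma}\label{l:mixed}
Let $0\le i_1,\dots,i_k\le n$ and $q(t):=\#\{l:i_l>t\}$. Uniformly in the $i_l$,
$$\int_X\omega_{i_1}\wedge\dots\wedge\omega_{i_k}\le e^{o(n)}\prod_{t=0}^{n-1}d_{q(t)}.$$
If one of the $i_l$ equals $j_n$, the integral is at most $e^{o(n)}\kappa^n$.
\end{lemma}

\begin{proof}
Order the indices increasingly and put $i_0=0$. The class of the product is obtained by alternately multiplying by $\{\omega\}$ and applying $(f^{i_{l+1}-i_l})^*$ on $H^{k-l,k-l}(X)$. This gives the first bound. Suppose that some $i_l$ equals $j_n$. If $q(j_n)<p$, then $q(t)<p$ for all $t\ge j_n$. Otherwise $p<k$ and $q(t)>p$ for all $t<j_n$. The second bound follows.
\end{proof}

\begin{theorem}\label{t:gap}
The number $\lambda$ is a simple eigenvalue of $T:=f^*|_{H^{p,p}(X)}$. If $p<k$, the other eigenvalues have modulus at most $\sqrt{d_{p-1}d_{p+1}}\le\lambda_*$.
\end{theorem}

\begin{proof}
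By the Perron--Frobenius theorem, $\lambda$ is an eigenvalue. We can assume $p<k$. Let $V$ be an invariant complex plane on which $T$ has eigenvalues $\lambda$ and $\zeta$. We have to show that $|\zeta|^2\le d_{p-1}d_{p+1}$.

Fix $n$. For $s>0$, let $\|\cdot\|_s$ be the $L^2$-norm of harmonic representatives for the K\"ahler form $\varpi_s:=\omega+s\omega_n$. Let $g(s)$ be $s^{2p}$ times the Gram determinant of a fixed basis of $V$ for this norm.

We first claim that $sg'/g\ge c$ for a constant $c>0$ depending only on $k$. A harmonic form minimizes the norm in its class. So we can differentiate $s^p\|b\|_s^2$ while keeping the harmonic representative of $b$ fixed. At a given point, choose a $\varpi_s$-orthonormal coframe in which $s\omega_n$ is diagonal, with eigenvalues $\tau_i\in[0,1]$. Let $b_{IJ}$ be the coefficients of the harmonic form. The operator $s\partial_s$ multiplies the term $|b_{IJ}|^2$ of the integrand by
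$$w_{IJ}=p+\sum_i\tau_i-\sum_{i\in I}\tau_i-\sum_{i\in J}\tau_i=p-|I\cap J|+\sum_{i\in I\cap J}(1-\tau_i)+\sum_{i\notin I\cup J}\tau_i\ \ge0 .$$
For $I\ne J$ we have $w_{IJ}\ge1$ and $w_{II}+w_{JJ}\ge2$. Thus all the weights are $\ge1$, except possibly one diagonal weight. Take an orthonormal basis $b_1,b_2$ of $V$ with $b_2\cdot\{\varpi_s\}^{k-p}=0$. The product of the harmonic form of $b_2$ with $\varpi_s^{k-p}$ is harmonic and has integral zero, so it vanishes. Hence at every point each diagonal coefficient is minus the sum of the others, and $\sum w_{IJ}|b_{IJ}|^2\ge c\sum|b_{IJ}|^2$. Since $sg'/g$ is the sum of the contributions of $b_1$ and $b_2$, the claim follows.

The norm $\|\cdot\|_s$ is computed in cohomology from the Lefschetz decomposition. By Cramer's rule, $g$ is therefore a rational function of degree bounded independently of $n$. So $sg'/g$ is a sum of boundedly many terms $\pm s/(s-s_i)$. Given $0<\delta<c$, it is within $\delta$ of an integer for $\log s$ outside a set of bounded measure. There it is $\ge1-\delta$, by the claim. With $s_-:=(d_{p-1}/\lambda)^n$ and $s_+:=(\lambda/d_{p+1})^n$, we get
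\begin{equation}\label{e:slope}
\log\frac{g(s_+)}{g(s_-)}\ge(1-\delta)\,n\log\frac{\lambda^2}{d_{p-1}d_{p+1}}-C_\delta .
\end{equation}

For $s_-\le s\le s_+$, log-concavity gives $v_s:=\int\varpi_s^k\le e^{o(n)}s^p\lambda^n$. Let $\alpha$ and $\beta$ be fixed smooth closed forms of bidegrees $(k-p,k-p)$ and $(p,p)$. For the metric $\varpi_s$, the pointwise norm of $\alpha$ is $O(1)$ and that of $(f^n)^*\beta$ is $O(s^{-p})$. For a fixed norm $|\cdot|$ on $V$, Poincar\'e duality and the first bound give $\|b\|_s^2\gtrsim|b|^2/v_s$. The second bound gives $\|T^nb\|^2_s\lesssim s^{-2p}v_s|b|^2$. As $\det T|_V=\lambda\zeta$, we obtain
$$e^{-o(n)}\lambda^{-2n}\le g(s)\le e^{o(n)}|\zeta|^{-2n}.$$
Compare with \eqref{e:slope}, and let $n\to\infty$ and then $\delta\to0$.
\end{proof}

Let $\Theta$ be the harmonic form in the class of $\Delta$ for the product metric, and put $g_n:=(\id,f^n):X\to X^2$.

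\begin{proposition}\label{p:main}
There is a distribution $\mu$ with $\langle\mu,1\rangle=1$ such that
$$\Big|\int_X(\phi\circ f^{j_n})\,g_n^*\Theta-\lambda^n\langle\mu,\phi\rangle\Big|\le e^{o(n)}(\lambda\lambda_*)^{n/2}\|\phi\|_{\mathcal C^2}.$$
When $X=\P^k$, one can replace $(\lambda\lambda_*)^{n/2}$ by $\lambda_*^n$.
\end{proposition}

\begin{proof}
Assume $\|\phi\|_{\mathcal C^2}\le1$. By the K\"unneth formula, $\Theta$ is a sum of forms $\alpha(x)\wedge\beta(y)$ with $\alpha,\beta$ harmonic and of pure type. If $\beta$ has type $(s,t)$, the Cauchy--Schwarz inequality bounds the mass of $(f^n)^*\beta$ by $e^{o(n)}(d_sd_t)^{n/2}$, see \cite[Le.~4.1]{Vu}. So the terms with $(s,t)\ne(p,p)$ go into the error. On $\P^k$ only $s=t$ occurs.

Identify classes with harmonic forms, and define endomorphisms $J_{a,b}$ of $H^{p,p}(X)$ by
$$\alpha\cdot J_{a,b}\beta:=\int_X(\phi\circ f^a)\,\alpha\wedge(f^{a+b})^*\beta .$$
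The remaining terms add up to $\tr J_{j_n,n-j_n}$. By the $\ddc$-lemma, we have $f^*\beta=T\beta+\ddc\gamma$ and $\alpha=d_k^{-1}f^*\alpha'+\ddc\gamma'$. Here $\gamma,\gamma'$ are smooth and $\alpha'$ is the harmonic form of $f_*\{\alpha\}$. Move $\ddc$ onto $\phi$ by Stokes' theorem. Since $\pm\ddc\phi\lesssim\omega$, Lemma \ref{l:mixed} gives
\begin{equation}\label{e:J}
\|J_{a,b+1}-J_{a,b}T\|\le e^{o(a+b)}\lambda^a\lambda_*^b,\qquad \|J_{a+1,b}-TJ_{a,b}\|\le e^{o(a+b)}\lambda_*^a\lambda^b .
\end{equation}

Let $\Pi$ be the spectral projector of $T$ for $\lambda$. We have $\|J_{a,0}\|\le e^{o(a)}\lambda^a$. So the first inequality and Theorem \ref{t:gap} imply $\|J_{a,b}(\id-\Pi)\|\le e^{o(a+b)}\lambda^a\lambda_*^b$. This term vanishes when $p=k$.

Finally, put $t_n:=\lambda^{-n}\tr(J_{j_n,n-j_n}\Pi)$. By \eqref{e:J}, $|t_{n+1}-t_n|\le e^{o(n)}(\kappa/\lambda)^n$. Define $\langle\mu,\phi\rangle:=\lim t_n$. For $\phi=1$ we have $t_n=\tr\Pi=1$.
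\end{proof}

\section{Volume of dynamical balls}\label{s:balls}

Let $\mathcal P(X)$ be the set of smooth functions $\psi:X\to[-1,0]$ such that $\omega_\psi:=\omega+\ddc\psi\ge0$. Let $\rmax$ be a regularized maximum with $\max\le\rmax\le\max+1$, equal to $\max$ when its two arguments differ by at least $1$. The point of the next lemma is that the constant $6$ does not depend on the map.

\begin{lemma}\label{l:fine}
Let $g$ be a meromorphic self-map of $X$ which is holomorphic near a compact set $Z$. There is $r>0$ with the following property. For all $a\in Z$ and $\psi\in\mathcal P(X)$, there is $\psi'\in\mathcal P(X)$ such that $g^*\omega_\psi\le6\,\omega_{\psi'}$ on the ball $B(a,r)$.
\end{lemma}

\begin{proof}
Choose $\ell_a\le0$, smooth outside $a$, with $\ddc\ell_a\ge-C\omega$ and $|\ell_a-\log\dist(\cdot,a)|\le C$ uniformly in $a$. Put $b:=\ell_a/R$, where $R$ is large and independent of $a\in Z$. Then $b$ is $\omega$-p.s.h., the map $g$ is holomorphic on $U:=\{b<-1\}$, and $\omega=\ddc\varrho$ near $g(U)$ with $-1\le\varrho\le0$. The function $h:=(\psi+\varrho)\circ g-4$ is p.s.h. on $U$ with values in $[-6,-4]$. Define $6\psi':=\rmax(b,h)$ on $U$ and $6\psi':=b$ elsewhere. Then $\psi'\in\mathcal P(X)$, and $6\psi'=h$ on $\{b<-7\}$.
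\end{proof}

Put $\dist_n(x,y):=\max_{0\le j\le n}\dist(f^jx,f^jy)$, and let $B_n(a,r)$ denote the balls for this distance. We obtain a form of Yomdin's local volume estimate \cite{Yom}.

\begin{corollary}\label{c:yomdin}
Let $f$ be holomorphic and $\eta>0$. There is $r>0$ such that for all $a$, $n$ and $\psi\in\mathcal P(X)$, some $\psi'\in\mathcal P(X)$ satisfies $(f^n)^*\omega_\psi\le6e^{\eta n}\omega_{\psi'}$ on $B_n(a,r)$.
\end{corollary}

\begin{proof}
Choose $m$ with $6\le e^{\eta m}$, and $r$ suitable for $g=f,\dots,f^m$. Cut $[0,n]$ into $\lceil n/m\rceil$ blocks of length at most $m$. Apply Lemma \ref{l:fine} to each of them, starting from the last.
\end{proof}

In the rest of this section, $X\subset\P^\ell$ is projective, $\omega$ is the Fubini--Study form, and $f$ is a rational map with a dominant degree. Represent $f$ by a tuple $F$ of homogeneous polynomials of degree $\Lambda$, with a component $F_0$ which is nonzero on $X$. Choose a homogeneous polynomial $s$, nonzero on $X$, which is divisible by $F_0$ and vanishes on $I(f)$ and on the critical set. After scaling $F$ and $s$, the functions
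$$v_l:=\log\frac{\|F^l(z)\|}{\|z\|^{\Lambda^l}}=\sum_{j<l}\Lambda^{l-1-j}v_1\circ f^j,\qquad w:=\log\frac{|s(z)|}{\|z\|^{\deg s}}$$
are $\le0$ on $X$. We have $|v_1|\le|w|+C$, and $\omega_l=\Lambda^l\omega+\ddc v_l$ where $v_l$ is finite.

\begin{lemma}\label{l:crude}
For $\psi\in\mathcal P(X)$ and $L>0$, there is $\psi'\in\mathcal P(X)$ such that $(f^l)^*\omega_\psi\le(\Lambda^l+L+3)\,\omega_{\psi'}$ on $\{v_l\ge-L\}$.
\end{lemma}

\begin{proof}
Take $\psi':=(\Lambda^l+L+3)^{-1}\rmax(\psi\circ f^l+v_l,-L-3)$. This function is constant near $\{v_l=-\infty\}$, hence smooth.
\end{proof}

Let $\vartheta_n$ be the probability measure proportional to $\omega^{k-p}\wedge\omega_n^p$. The following is a variant of a theorem of De Th\'elin--Vigny \cite{TV}. Their hypothesis, the convergence of logarithmic integrals, is replaced by a bound.

\begin{proposition}\label{p:entropy}
Let $A>0$ and let $l_n=o(n)$ be integers. Assume that for infinitely many $n$ there is a Borel set $E_n$ with $\vartheta_n(E_n)\ge1/2$ on which, uniformly,
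$$\sum_{j=l_n}^{n-l_n}|w\circ f^j|\le An,\qquad\max_{0\le j\le n}|w\circ f^j|\le e^{o(n)}.$$
Then $f$ has an adapted measure of entropy $\log\lambda$.
\end{proposition}

\begin{proof}
Let $\vartheta_n'$ be the normalized restriction of $\vartheta_n$ to $E_n$. Let $\mu$ be a limit value of the averages of $f^j_*\vartheta_n'$ over $l_n\le j\le n-l_n$. By lower semicontinuity, $\int|w|\,d\mu\le A$. So $f$ is continuous $\mu$-almost everywhere, and $\mu$ is invariant and adapted. Its entropy is at most $\log\lambda$ by \cite{DS05,Gue}.

Fix $\eta>0$ and $m$ with $6\le e^{\eta m}$. Cut $[0,n]$ into a first block $[0,l_n]$, inner blocks of length $m$, and a last block of length between $l_n$ and $l_n+m$. Let $A'$ be a large constant and $a\in E_n$. Call an inner block $[t,t+m]$ \emph{bad} if $|w(f^ja)|>A'$ for some $t\le j<t+m$. The number $b$ of bad blocks is at most $An/A'$. Let $r$ be given by Lemma \ref{l:fine} for $g=f^m$ and the compact set $Z:=\{|w\circ f^j|\le A'\text{ for }0\le j<m\}$.

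For $x\in E_n$ and the $i$-th bad block $[t,t+m]$, let $L_i(x)$ be the least integer larger than $|v_m(f^tx)|$. Then $\sum_iL_i(x)\le C_1n$, with $C_1$ independent of $A'$. Hence the number of possible sequences $(L_i)$ and the product $\prod_i(\Lambda^m+L_i+3)$ are both at most $(C_2n/b)^b$. We choose $A'$ so large that this is at most $e^{\eta n}$.

Let $B$ be the set of $x\in E_n$ with a given sequence $(L_i)$ and with $\dist(f^jx,f^ja)<r$ for $l_n\le j\le n-l_n$. Start from $\psi=0$ and go backwards through the blocks. Use Lemma \ref{l:fine} on the inner blocks which are not bad, and Lemma \ref{l:crude} on all the others. The two outer blocks cost a factor $e^{o(n)}$. We obtain $\psi\in\mathcal P(X)$ with $\omega_n\le e^{2\eta n+o(n)}\omega_\psi$ on $B$. Since $\int\omega^{k-p}\wedge\omega_\psi^p=\int\omega^k$, it follows that $\vartheta_n(B)\le e^{2k\eta n+o(n)}\lambda^{-n}$.

Let $\mathcal Q$ be a finite partition into sets of diameter $<r$ with $\mu$-null boundaries. Summing over the sequences $(L_i)$, we see that every atom of $\bigvee_{j=l_n}^{n-l_n}f^{-j}\mathcal Q$ has $\vartheta'_n$-measure at most $e^{(2k+1)\eta n+o(n)}\lambda^{-n}$. Misiurewicz's argument \cite[proof of Th.~8.6]{Wal} applies because the iterates of $f$ are continuous $\mu$-almost everywhere. It gives $h_\mu(f)\ge\log\lambda-(2k+1)\eta$. Let $\eta\to0$.
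\end{proof}

\section{Intersection of the graph with the diagonal}\label{s:graph}

In this section $f$ is again holomorphic with a dominant degree. Let $\sigma:\widehat{X^2}\to X^2$ be the blowup along $\Delta$, with exceptional hypersurface $\widehat\Delta$. Let $\widehat\Gamma_n$ be the strict transform of $\Gamma_n$, and $\nu_x$ the coefficient of the fiber $\sigma^{-1}(x,x)$ in the cycle $\widehat\Gamma_n\cdot\widehat\Delta$. For $x\in\Per_n$ this is the usual multiplicity \cite[Le.~3.4]{Vu}. The other points with $\nu_x>0$ are the exotic ones, and $\tilde P_n:=\sum_x\nu_x$.

Let $\Omega$ be the product K\"ahler form on $X^2$. Choose a smooth function $Q:X^2\to[0,1]$, positive outside $\Delta$, which in local coordinates near $\Delta$ is a positive definite Hermitian form in $x-y$ with smooth coefficients. Put $u:=\frac12\log Q$. For a large constant $A$, the form $\widehat\omega:=A\Omega+\ddc u$ extends from $X^2\setminus\Delta$ to a K\"ahler form on $\widehat{X^2}$. The integral of $\widehat\omega^{k-1}$ on each fiber of $\widehat\Delta$ is $1$.

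We use the Green form of the diagonal, see \cite{DS10}. There are smooth $(k-1,k-1)$-forms $\gamma_1,\gamma_2$ on $\widehat{X^2}$ such that $G:=\sigma_*(u\gamma_1+\gamma_2)$ satisfies $[\Delta]=\Theta+\ddc G$. Fix a smooth function $\chi$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For small $\rho>0$, put
$$G_\rho:=\chi(u-\log\rho)G,\qquad\Delta_\rho:=\Theta+\ddc G_\rho,\qquad\Omega_\rho:=A\Omega+\tfrac12\ddc\log(Q+\rho^2).$$
These forms are smooth on $X^2$. Both $\Delta_\rho$ and $G-G_\rho$ are supported in $\{u\le\log\rho-1\}$, so $\Delta_\rho$ is a Thom form for $\Delta$. Outside $\Delta$ we have
\begin{equation}\label{e:Omega}
\Omega_\rho=\frac{\rho^2}{Q+\rho^2}A\Omega+\frac{Q}{Q+\rho^2}\,\widehat\omega+\frac{2Q\rho^2}{(Q+\rho^2)^2}\,du\wedge d^cu .
\end{equation}
Near $\Delta$, the form $\widehat\omega+du\wedge d^cu$ is comparable to $\Omega+|x-y|^{-2}\ddc|x-y|^2$. We deduce that $\Omega_\rho$ is K\"ahler and that, with constants independent of $\rho$:

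$\bullet$ $\Omega_\rho\gtrsim\rho^{-2}\ddc|x-y|^2$ where $Q\lesssim\rho^2$;

$\bullet$ the pointwise norms of $G_\rho$ and $\Delta_\rho$ for the metric $\Omega_\rho$ are $O(|\log\rho|)$.

\noindent On $X$, define
$$\mathcal R_\rho:=\{x:Q(x,f^nx)<\rho^2\},\qquad\Xi_\rho:=\omega_0+\dots+\omega_n+g_n^*\Omega_\rho .$$
The measure $g_n^*\Delta_\rho$ has compact support in $\mathcal R_\rho$. By the above and Lemma \ref{l:mixed},
\begin{equation}\label{e:two}
|g_n^*\Delta_\rho|\lesssim|\log\rho|\,\Xi_\rho^k,\qquad\int_X\omega_{j_n}\wedge\Xi_\rho^{k-1}\le e^{o(n)}\kappa^n .
\end{equation}

\begin{lemma}\label{l:mult}
$(i)$ If $W$ is a union of connected components of $\mathcal R_\rho$, then $\sum_{x\in W}\nu_x\lesssim\int_W\Xi_\rho^k$.

$(ii)$ Let $W$ be a component contained in a coordinate ball. Then the fixed points of $f^n$ in $W$ are isolated, and $\int_Wh\,g_n^*\Delta_\rho=\sum_{x\in W}\nu_xh(x)$ for every pluriharmonic function $h$ on $W$.
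\end{lemma}

\begin{proof}
$(i)$ Put $u':=\rmax(u,\log\rho-3)$ and $\Omega':=A\Omega+\ddc u'$. By \eqref{e:Omega}, $0\le\Omega'\lesssim\Omega_\rho$. On the blowup, $\Omega'-\widehat\omega=[\widehat\Delta]+\ddc(u'-u)$. The function $u'-u$ has compact support in the part $\widehat W$ of $\widehat\Gamma_n$ lying over $W$. By Stokes' theorem,
$$\int_{\widehat W}(\Omega'^k-\widehat\omega^k)=\int_{\widehat W}[\widehat\Delta]\wedge\sum_{i=0}^{k-1}\Omega'^i\wedge\widehat\omega^{k-1-i}\ge\sum_{x\in W}\nu_x .$$

$(ii)$ The fixed points in $W$ form a compact analytic subset of a ball, hence a finite set. By Stokes' theorem, $\int_Wh\,g_n^*\Delta_t$ does not depend on $t\in(0,\rho]$. Let $t\to0$, with $n$ fixed. By the \L ojasiewicz inequality, the support of $g_n^*\Delta_t$ in $W$ lies within distance $O(t^c)$ of the fixed points, for some $c>0$. The integral of this measure near a fixed point $x$ is the intersection index $\nu_x$, and its total variation is $O(|\log t|)$ by \eqref{e:two}. The formula follows.
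\end{proof}

Fix $\eta>0$ and a Lipschitz constant $M\ge2$ of $f$. We write $a\preceq b$ if $a\le C_\eta e^{C\eta n}b$, where $C$ depends only on $k$. From now on $n$ is large and $M^{-3n}\le\rho\le M^{-n}$. Separated sets refer to $\dist_n$.

\begin{lemma}\label{l:vol}
If $r=r(\eta)$ is small enough, then for every $a\in X$ we have $\int_{B_n(a,5r)}\Xi_\rho^k\preceq1$, and $B_n(a,4r)$ contains $\preceq1$ points of any $(r/2)$-separated set.
\end{lemma}

\begin{proof}
There is $\psi\in\mathcal P(X^2)$ with $\Omega_\rho\lesssim n(\Omega+\ddc\psi)$, because the potential of $\Omega_\rho$ is $O(n)$. Apply Corollary \ref{c:yomdin} to the self-map $\id\times f$ of $X^2$ at $(a,a)$, and restrict to the diagonal. Apply it also to $f$ with $\psi=0$, for each time $j\le n$. We obtain a semipositive form $\omega'$ in the class of $\omega$ with $\Xi_\rho\preceq\omega'$ on $B_n(a,5r)$. This proves the first assertion.

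For the second one, we argue as Gromov \cite{Gro}. Lelong's inequality, applied in coordinates to the image of $x\mapsto(x,fx,\dots,f^nx)$, shows that every ball $B_n(x,r/4)$ has $\Xi_\rho^k$-mass $\gtrsim r^{2k}$.
\end{proof}

We fix such an $r$, so small that balls of radius $10r$ in $X$ lie in coordinate balls.

\begin{lemma}\label{l:diam}
Let $(a_i)$ be an $(r/2)$-separated family, and let $K_i$ be connected subsets of $B_n(a_i,2r)\cap\mathcal R_\rho$. Then $\sum_i(\diam f^{j_n}(K_i))^2\preceq\kappa^n$.
\end{lemma}

\begin{proof}
Write $\Xi$ for $\Xi_\rho$. By Lemma \ref{l:vol}, a point lies in $\preceq1$ of the balls $B_n(a_i,4r)$. In view of \eqref{e:two}, it suffices to prove, for each pair $(a,K)=(a_i,K_i)$, that
\begin{equation}\label{e:diam}
(\diam f^{j_n}(K))^2\preceq\int_{B_n(a,4r)}\omega_{j_n}\wedge\Xi^{k-1}.
\end{equation}
Let $C_0$ be a large constant. Taking a product of $n+2$ cut-off functions, we get a smooth function $0\le\theta\le1$, equal to $1$ on $B_n(a,3r)\cap\mathcal R_{C_0\rho}$, with compact support in $B_n(a,4r)$ and with $|d\theta|_\Xi\lesssim n/r$. Let $z$ be the composition of $f^{j_n}$ with a holomorphic coordinate near $f^{j_n}(a)$. We choose it so that $\xi:=\operatorname{Re}z$ maps $K$ onto an interval of length $\gtrsim\diam f^{j_n}(K)$.

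Let $t$ be a regular value of $\xi$ in this interval, and let $x\in K$ with $\xi(x)=t$. In coordinates near the orbit of $x$, consider the holomorphic embedding
$$y\longmapsto\big(y,fy,\dots,f^ny,\ r\rho^{-1}(f^ny-y)\big).$$
Its image is closed in a Euclidean ball of radius $cr$ about the image of $x$, with $c>0$ independent of $n$. On the preimage of this ball, $\theta=1$ and the Euclidean form is $\lesssim\Xi$. Apply Lelong's inequality to the hypersurface $\{z=z(x)\}$, and then Stokes' theorem on $\{\xi=t,\ \operatorname{Im}z\ge\operatorname{Im}z(x)\}$. We get
$$r^{2k-2}\lesssim\int_{\{z=z(x)\}}\theta\,\Xi^{k-1}\le\int_{\{\xi=t\}}|d\theta\wedge\Xi^{k-1}|\lesssim\frac nr\,\mathrm{vol}_\Xi\big(\{\xi=t\}\cap\supp\theta\big).$$
Integrating in $t$, the coarea formula gives $\diam f^{j_n}(K)\preceq\int_{\supp\theta}|d\xi|_\Xi\,\Xi^k$. Now $|d\xi|^2_\Xi\,\Xi^k\lesssim\omega_{j_n}\wedge\Xi^{k-1}$. So \eqref{e:diam} follows from the Cauchy--Schwarz inequality and Lemma \ref{l:vol}.
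\end{proof}

Take now $\rho:=M^{-3n}$. A component of $\mathcal R_\rho$ is \emph{small} if its diameter for $\dist_n$ is less than $r$. Let $\mathcal L$ be the union of the other components. Here is the key estimate.

\begin{proposition}\label{p:large}
We have $\int_{\mathcal L}\Xi_\rho^k\preceq\kappa^n$.
\end{proposition}

\begin{proof}
Let $a_1,\dots,a_N$ be a maximal $r$-separated subset of $\mathcal L$. By Lemma \ref{l:vol}, it is enough to show that $N\preceq\kappa^n$. There is a path $K_i\subset\mathcal R_\rho$ which starts at $a_i$ and stops when its $\dist_n$-distance to $a_i$ first equals $r/3$. This distance is attained at some time $j\le n$. At the cost of a factor $n+1$, we can assume that $j$ is the same for all $i$. Choose $0\le s<n$ with $s+j_n\equiv j$ modulo $n$.

For $x\in\mathcal R_\rho$ and $0\le t\le n$, we have $\dist(f^tx,f^{t+n}x)\lesssim M^{-2n}$. Hence $f^s(\mathcal R_\rho)\subset\mathcal R_{\rho'}$ with $\rho':=M^{-n}$. Moreover, for $x,y\in\mathcal R_\rho$ and $0\le t\le2n$, the distance $\dist(f^tx,f^ty)$ depends only on $t$ modulo $n$, up to $O(M^{-2n})$. It follows that the points $f^s(a_i)$ are $(r/2)$-separated, that $f^s(K_i)\subset B_n(f^sa_i,r)$, and that $\diam f^{j_n}(f^sK_i)\ge r/4$. Lemma \ref{l:diam}, applied with $\rho'$, gives $N\preceq\kappa^n$.
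\end{proof}

\begin{theorem}\label{t:trace}
We have $\tilde P_n-P_n\le e^{o(n)}\kappa^n$ and, uniformly in $\phi$,
$$\Big|\sum_{x\in\Per_n}\nu_x\phi(x)-\int_X(\phi\circ f^{j_n})\,g_n^*\Theta\Big|\le e^{o(n)}\kappa^n\|\phi\|_{\mathcal C^2}.$$
\end{theorem}

\begin{proof}
By Lemma \ref{l:mult} and Proposition \ref{p:large}, all exotic points lie in $\mathcal L$ and $\sum_{x\in\mathcal L}\nu_x\preceq\kappa^n$. As $\eta$ is arbitrary, the first assertion follows.

Assume that $\phi$ is real with $\|\phi\|_{\mathcal C^2}\le1$, and put $\Phi:=\phi\circ f^{j_n}$. The map $f$ permutes $\Per_n$. It preserves multiplicities, by the commutativity of the fixed point index. So we can replace $\phi$ by $\Phi$ in the sum. By Stokes' theorem and \eqref{e:two},
$$\Big|\int_X\Phi\,g_n^*(\Delta_\rho-\Theta)\Big|=\Big|\int_X\ddc\Phi\wedge g_n^*G_\rho\Big|\lesssim n\int_X\omega_{j_n}\wedge\Xi_\rho^{k-1}\preceq\kappa^n .$$
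It remains to compare the integrals of $\Phi$ against $g_n^*\Delta_\rho$ and $\sum_{x\in\Per_n}\nu_x\delta_x$. Both measures have total variation $\preceq\kappa^n$ on $\mathcal L$.

Let $W$ be a small component and $\delta_W:=\diam f^{j_n}(W)$. On $f^{j_n}(W)$, the function $\phi$ differs by $O(\delta_W^2)$ from its affine Taylor polynomial, which is pluriharmonic. By Lemma \ref{l:mult} and \eqref{e:two}, the two integrals over $W$ differ by $\preceq\delta_W^2\int_W\Xi_\rho^k$. Only finitely many $W$ carry either measure. Take a maximal $r$-separated subset $(a_i)$ of $X$, and assign each such $W$ to an index $i$ with $W\subset B_n(a_i,2r)$. Let $K_i$ be a component assigned to $i$ for which $\delta_W$ is largest. By Lemmas \ref{l:vol} and \ref{l:diam},
$$\sum_W\delta_W^2\int_W\Xi_\rho^k\preceq\sum_i\delta_{K_i}^2\preceq\kappa^n .\qedhere$$
\end{proof}

\section{Heights of orbits}\label{s:height}

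Let $X\subset\P^\ell$, $f$, $F$ and $s$ be as in Section \ref{s:balls}, before scaling, with $p<k$. They are defined over a finitely generated field $\K\subset\C$. Choose an integral closed subscheme $\mathcal B$ of a projective space over $\Z$ with function field $\K$. Let $e+1$ be its dimension and $H$ its hyperplane bundle. All hyperplane bundles carry the Fubini--Study metric. The embeddings $\K\to\C$ are the points $b\in\mathcal B(\C)$ lying over the generic point, and they have full measure for $c_1(H)^e$. Each of them gives a complex map $f_b$ with the same numbers $d_q$ and $P_n^\circ$ as $f$.

\begin{theorem}\label{t:mme}
For almost every $b$, the map $f_b$ has an adapted measure of entropy $\log\lambda$. If $\K$ is a number field, this holds for every $b$, and in particular for $f$.
\end{theorem}

We need two facts on arithmetic intersection numbers, see \cite[\S1--2]{Mor}.

(F1) Products of hyperplane bundles have nonnegative intersection numbers with effective cycles. If $R$ is such a product and $\xi$ is a nonzero section of a Hermitian line bundle $M$, then $M\cdot R=\operatorname{div}(\xi)\cdot R-\int\log\|\xi\|\,c_1(R)$.

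(F2) Suppose that the factors of a product which are pulled back from a base are as many as the dimension of that base. Then the product equals their intersection number on the base, times the degree of the other factors on the generic fiber.

Let $\mathcal Y_n\subset\mathcal B\times(\P^\ell_\Z)^{n+1}$ be the closure of the set of orbit segments $(x,fx,\dots,f^nx)$, and $Y_n$ its generic fiber over $\mathcal B$. Let $L_0,\dots,L_n$ be the hyperplane bundles of the factors. For a homogeneous polynomial $R$ in the $L_j$, we write $(R)$ for its degree on $Y_n$ if $\deg R=k$. We write $\langle R\rangle$ for the arithmetic intersection number $R\cdot H^e$ on $\mathcal Y_n$ if $\deg R=k+1$. These numbers do not change when $n$ is increased. Put $\delta_q(n):=(L_0^{k-q}L_n^q)=d_q^{\,n}e^{o(n)}$.

Siu's criterion \cite[Th.~2.2.15]{Laz} says that a difference $D-D'$ of nef classes on a variety of dimension $t$ is big if $D^t>tD^{t-1}D'$. We also use the inequality
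\begin{equation}\label{e:geom}
(L_{j+m}^qR)\le C\delta_q(m)\,(L_j^qR)
\end{equation}
for monomials $R$, where $C$ is independent of $j,m,R$, see \cite{DS05,Dang}.

\begin{lemma}\label{l:transfer}
Let $0\le i<k$. Let $M=\sum_{t=0}^mc_tL_t$, with $c_t\in\Q$, be big on the intersection of $Y_m$ with $i$ generic hyperplanes of the last factor. Put $M_j:=\sum c_tL_{j+t}$ and $S_j:=L_j+\dots+L_{j+m}$. There is $C$ such that, for all $j\ge0$ and all monomials $R$ of degree $k-i$,
$$\langle L_{j+m}^iM_jR\rangle\ge-C\,(S_j^iR).$$
\end{lemma}

\begin{proof}
Let $\mathcal B'$ be the product of $\mathcal B$ with $i$ copies of the dual projective space, whose hyperplane bundles are denoted by $H_1,\dots,H_i$. Put $P:=H^eH_1^\ell\cdots H_i^\ell$. For $n\ge j+m$, let $\mathcal Z_{n,j}\subset\mathcal Y_n\times_{\mathcal B}\mathcal B'$ be the locus where the $i$ hyperplanes contain the point $x_{j+m}$. It is a product of projective bundles over $\mathcal Y_n$, so it is integral. The shift by $j$ maps it onto $\mathcal Z_{m,0}$.

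By hypothesis, a multiple of $M$ has a nonzero section on the generic fiber of $\mathcal Z_{m,0}\to\mathcal B'$. After twisting by a multiple of $H+\sum H_l$, we get a nonzero global section. Its pull-back to $\mathcal Z_{n,j}$ is nonzero and has the same supremum norm. By (F1) and (F2),
$$\mathcal Z_{n,j}\cdot M_jRP\ge-C\,(L_{j+m}^iR).$$

The scheme $\mathcal Z_{n,j}$ is cut out successively by the tautological sections of the bundles $L_{j+m}+H_l$. The integral of the logarithm of the norm of such a section over the dual projective space is a constant, by unitary invariance. Applying (F1) and (F2) $i$ times, we find that $\mathcal Z_{n,j}\cdot M_jRP$ differs from $\langle L_{j+m}^iM_jR\rangle$ by a constant times $(L_{j+m}^{i-1}M_jR)$. There is no such term if $i=0$. The lemma follows.
\end{proof}

In the next proof, the first step follows Dang's proof of \eqref{e:geom}; for number fields, compare \cite{Song}. The three-term inequality in the second step is of the kind used in \cite{MW,Xie}.

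\begin{proposition}\label{p:height}
There are $C>0$, $0<\theta<1$ and positive numbers $\epsilon_n\to0$ such that, for $0\le j\le n$,
$$a_j:=\langle L_jL_0^{k-p}L_n^p\rangle\le C\delta_p(n)W_{n,j},\qquad\text{where }W_{n,j}:=1+e^{\epsilon_nn}\theta^{\min(j,n-j)}.$$
\end{proposition}

\begin{proof}
We first bound $a_0$ and $a_n$. For $1\le q\le k$, put $x_q(n):=\langle L_0^{k+1-q}L_n^q\rangle$. Fix $m$. By Siu's criterion, Lemma \ref{l:transfer} applies to $M=2k\frac{\delta_{i+1}(m)}{\delta_i(m)}L_0-L_m$. Use it for $i=q-1,\dots,0$, with $R=L_j^{q-1-i}L_0^{k+1-q}$, and bound the errors by \eqref{e:geom}. We get
$$x_q(j+m)\le(2k)^q\frac{\delta_q(m)}{\delta_0(m)}\,x_q(j)+C_m\,\delta_{q-1}(j).$$
As $m$ is arbitrary, $\limsup x_q(n)^{1/n}\le\max(d_q,d_{q-1})\le\lambda$. Therefore
$$a_0+a_n=x_p(n)+x_{p+1}(n)\le e^{o(n)}\delta_p(n).$$

Next, we have $((L_0+L_{2m})^k)\ge\delta_p(2m)=\lambda^{2m}e^{o(m)}$. On the other hand, \eqref{e:geom} gives
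$$\big(L_m(L_0+L_{2m})^{k-1}\big)\lesssim\max_q\delta_q(m)\delta_{q+1}(m)\le(\lambda\lambda_*)^me^{o(m)}.$$
So we can fix $m$ such that $L_0+L_{2m}-3L_m$ is big. Lemma \ref{l:transfer} with $i=0$ yields
$$3a_j\le a_{j-m}+a_{j+m}+C\delta_p(n)\qquad\text{for }m\le j\le n-m.$$
Since each $L_t$ is big, it also yields $a_j\le C(a_0+a_n+\delta_p(n))$ for $j<m$ and for $j>n-m$. Put $\theta:=2^{-1/m}$. For $C'$ large, the sequence $C'\delta_p(n)+C'(\theta^j+\theta^{n-j})(a_0+a_n)$ satisfies the reverse inequalities. By the maximum principle, it bounds $a_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mme}]
After clearing denominators, $s$ is a section over $\mathcal Y_0$ of $(\deg s)L_0+cH$ for some integer $c$. Subtract a constant from $\log\|s\|$ to get a function $w\le0$ on $\mathcal Y_0(\C)$. On the fiber over an embedding $b$, it is a function of the kind considered in Section \ref{s:balls}. Let $\vartheta_{n,b}$ be the measure $\vartheta_n$ of $f_b$. By (F1), (F2) and Proposition \ref{p:height},
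$$\int_{\mathcal B(\C)}\Big(\int|w\circ f_b^j|\,d\vartheta_{n,b}\Big)c_1(H)^e\lesssim1+\frac{a_j}{\delta_p(n)}\lesssim W_{n,j}.$$
Put $\Psi_{n,b}:=\frac1n\sum_{j=0}^nW_{n,j}^{-1}|w\circ f_b^j|$. By Fatou's lemma, for almost every $b$ there is $A$ such that $\int\Psi_{n,b}\,d\vartheta_{n,b}\le A$ for infinitely many $n$. When $\K$ is a number field, $\mathcal B(\C)$ is finite and this holds for every $b$.

For these $n$, the set $E_n:=\{\Psi_{n,b}\le2A\}$ has measure at least $1/2$. We have $W_{n,j}\le e^{o(n)}$ for all $j$, and $W_{n,j}\le2$ for $l_n\le j\le n-l_n$ with some $l_n=o(n)$. So Proposition \ref{p:entropy} applies.
\end{proof}

\section{Number of isolated periodic points}\label{s:per}

\begin{proof}[Proof of Theorem \ref{t:holo}]
The action on cohomology is simple by Theorem \ref{t:gap}. Proposition \ref{p:main} and Theorem \ref{t:trace} give \eqref{e:equi} for a distribution $\mu$ with $\langle\mu,1\rangle=1$, together with the refinement for $\P^k$. Being a limit of invariant positive measures, $\mu$ is an invariant probability measure. Taking $\phi=1$ gives the first estimate in \eqref{e:count}. The second one is in Theorem \ref{t:trace}.
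\end{proof}

We recall the part of \cite[Th.~1.1]{LZb} that we need.

\begin{theorem}[Luo--Zhou]\label{t:LZ}
Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold with a dominant degree $\lambda=d_p$, $p<k$. Assume that $P_n^\circ\le\lambda^n+o(\lambda^n)$ and that $f$ has an adapted measure of entropy $\log\lambda$. Then $P_n^\circ=\lambda^n+o(\lambda^n)$.
\end{theorem}

\begin{lemma}\label{l:nonproj}
If $X$ is a non-projective compact K\"ahler surface and $d_2<d_1$, then $f$ has an adapted measure of entropy $\log d_1$.
\end{lemma}

\begin{proof}
If $X$ had algebraic dimension $1$, then $f$ would preserve the algebraic reduction, and the product formula \cite{DNT12} would give $d_2\ge d_1$. So the algebraic dimension is $0$, and the minimal model of $X$ is a torus or a K3 surface. Contracting its finitely many curves, we get a surface $X_0$ without curves, with at worst rational double points and with trivial canonical bundle. As $X_0$ has no curves, the induced self-map is holomorphic, finite, and unramified outside a finite set.

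If $d_2=1$, this map lifts to an automorphism of the minimal model. Its Green measure has entropy $\log d_1$ and is a product of currents with continuous potentials, see \cite{DS10}.

If $d_2>1$, the map is an orbifold self-covering, so the orbifold Euler number of $X_0$ is zero. The Ricci-flat orbifold metric of \cite{KT} is then flat, and $X_0$ is a finite quotient of a torus. The lift of the map to $\C^2$ has bounded derivative, so it is affine and induces a self-map of the torus. Haar measure has entropy $\log d_1$ for it.

In both cases the measure integrates quasi-p.s.h. functions. It therefore induces an invariant measure on $X$ with the same entropy, which is adapted by the \L ojasiewicz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mero}]
By Theorem \ref{t:mme} or Lemma \ref{l:nonproj}, some map with the same numbers $d_q$ and $P_n^\circ$ as $f$ has an adapted measure of entropy $\log\lambda$. By Theorem \ref{t:LZ}, either $\limsup\lambda^{-n}P_n^\circ>1$ or $\lambda^{-n}P^\circ_n\to1$. Together with the bound $P_n\le\lambda^ne^{o(n)}$ of \cite{DNT17}, this proves $(i)$.

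In situation $(b)$, we have $P_n^\circ\le P_n\le\tilde P_n=\lambda^n+o(\lambda^n)$ by \cite[Th.~1.1]{Vu}. So the first alternative is excluded, and $(ii)$ follows. Under the hypothesis of $(iii)$, the bound $P_n^\circ\le\lambda^n+o(\lambda^n)$ is \cite[Pro.~1.5]{LZb}, and we conclude in the same way.
\end{proof}

\begin{remark}\label{r:sharp}\rm
The exponent in Theorem \ref{t:holo} is optimal for all $1\le p\le k$. Take an integer matrix with real eigenvalues $\alpha_1\ge\dots\ge\alpha_p>1>\alpha_{p+1}\ge\dots\ge\alpha_k>0$. For $p<k$, the square of a suitable unit in a totally real field of degree $k$ gives one. Let it act on the $k$-th power of an elliptic curve. Then $d_q=(\alpha_1\cdots\alpha_q)^2$ and $P_n=\prod_i(1-\alpha_i^n)^2$. Hence $\lambda^n-P_n$ is comparable to $(\lambda\lambda_*)^{n/2}$.

On $\P^k$, consider $[z_0^\delta:\dots:z_k^\delta]$ with $\delta\ge2$. The number of points of $\Per_n$ on the coordinate hyperplanes is comparable to $\delta^{(k-1)n}=\lambda_*^n$, and these hyperplanes do not meet the support of $\mu$. So the refined estimate is optimal as well.
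\end{remark}

\end{document}
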